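\documentclass{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thma}{Theorem}
\newtheorem{cora}[thma]{Corollary}
\renewcommand{\thethma}{\Alph{thma}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbS}{\mathbb S}
\newcommand{\calP}{\mathcal P}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}

\begin{document}

\title{Exotic spheres of positive intermediate Ricci curvature}
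\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a homotopy sphere of dimension $d\ge5$ admits a metric of $k$-positive Ricci curvature for $k=\lfloor d/2\rfloor+2$ if and only if its $\alpha$-invariant vanishes. The proof combines a surgery theorem for weighted metrics with a geometric description of the framed bordism classes in the kernel of $\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian $d$-manifold has \emph{$k$-positive Ricci curvature} if the trace of its Ricci tensor over every tangent $k$-plane is positive. For $k=d$ this is positive scalar curvature, and for $k=1$ it is positive Ricci curvature. Frenck and Korda\ss\ \cite{FK} proved that for $d/2+2\le k<d$ the space of such metrics on a spin manifold has infinitely many non-trivial homotopy groups, as soon as it is non-empty. Whether it is non-empty is a separate problem, even for manifolds homeomorphic to a sphere:

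\begin{quote}
\centering\emph{Which simply connected manifolds of positive scalar curvature admit $k$-positive Ricci curvature?}
\end{quote}

For $k=2$ this is a question of Crowley and Wraith \cite[Question 1.7]{CW2}. For $k=d-1$ and $d\ge5$, Wolfson \cite{Wol} showed that all of them do. Homotopy spheres are the classical test case. A homotopy sphere $\Sigma^d$ with $d\ge 5$ has positive scalar curvature exactly when the index $\alpha(\Sigma)\in\KO_d$ of its Dirac operator vanishes \cite{Hit,GL,Sto}. We prove that there is no further obstruction anywhere in the range considered in \cite{FK}.

\begin{thma}\label{thm:A}
Let $\Sigma$ be a homotopy sphere of dimension $d\ge5$ and let $\lfloor d/2\rfloor+2\le k\le d$. Then $\Sigma$ admits a metric of $k$-positive Ricci curvature if and only if $\alpha(\Sigma)=0$.
\end{thma}

In particular, for $d\not\equiv1,2\pmod 8$ every homotopy sphere admits such a metric. Existence results for highly connected manifolds usually hold only after a connected sum with an unspecified homotopy sphere \cite{CW1,CW2}. In our range this ambiguity disappears.

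\begin{cora}\label{cor:B}
Let $d$ and $k$ be as in Theorem \ref{thm:A} and let $M^d$ be a closed connected spin manifold. Suppose that $M\#\Sigma$ admits $k$-positive Ricci curvature for some homotopy sphere $\Sigma$. Then $M$ admits $k$-positive Ricci curvature if and only if $\alpha(M)=0$.
\end{cora}

There is also a consequence for spaces of metrics. Call two metrics $g_0,g_1$ of $k$-positive Ricci curvature on $M$ \emph{concordant} if $M\times[0,1]$ has a metric of $(k+1)$-positive Ricci curvature equal to $g_i+dt^2$ near $M\times\{i\}$. A diffeomorphism $f$ of $M$ supported in a disc determines a homotopy $(d+1)$-sphere $\Sigma_f$. Hitchin \cite{Hit} used $\alpha(\Sigma_f)$ to distinguish $g$ from $f^*g$. Up to concordance this invariant is complete.

\begin{cora}\label{cor:C}
Let $d$ and $k$ be as in Theorem \ref{thm:A}, let $g$ be a metric of $k$-positive Ricci curvature on a closed connected spin manifold $M^d$, and let $f$ be a diffeomorphism supported in a disc. Then $g$ and $f^*g$ are concordant if and only if $\alpha(\Sigma_f)=0$.
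\end{cora}

\begin{rem}[State of the art]\leavevmode
\begin{enumerate}
\item Stronger curvature conditions are known for particular spheres. Boundaries of parallelizable manifolds have positive Ricci curvature by Wraith \cite{Wra}. Recent preprints construct positive sectional curvature on the homotopy spheres with $\alpha=0$ in dimensions $8$, $9$, $10$ and $13$ \cite{GG1,CDNZ,HLY,CDN}, and on some exotic spheres in infinitely many dimensions \cite{GG2}. Such constructions start from an explicit model of the sphere, and no model is available for a general element of the cokernel of $J$. We do not know of an earlier proof of the statement of Theorem \ref{thm:A} in all dimensions, even for $k=d-2$.
\item The surgery theorem of Wolfson and Hoelzel \cite{Wol,Hoe} needs codimension at least $d+2-k$. For $k\le d-3$, a homotopy sphere obtained from $S^d$ by such surgeries bounds a string manifold. Infinitely many homotopy spheres with $\alpha=0$ do not, because they are detected in $\mathrm{tmf}$ \cite{BMQ}. Theorem \ref{thm:A} applies to these as well.
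\item Surgery for positive Bakry--\'Emery Ricci curvature was studied by Reiser and Tripaldi \cite{RT}; see \cite{Li} for this weighted condition on homotopy spheres. In the present paper weights are only a tool, and the final metrics are unweighted. A different flexibility phenomenon for $k$-positive Ricci curvature was found by Chen and Zhang \cite{CZ}.
\end{enumerate}
\end{rem}

\subsection*{Outline of the argument}
Wolfson's theorem allows surgeries up to the middle dimension. It therefore suffices to find one manifold of $k$-positive Ricci curvature in each framed bordism class with $\alpha=0$.

Suppose first that the class contains a bundle with fibre $S^3\times S^3$ over a closed, simply connected, non-spin manifold $U$. Give both spheres the radius $\epsilon e^{\Phi/6}$, where $\Phi$ is a function on $U$. As $\epsilon\to0$, six Ricci eigenvalues tend to $+\infty$, and the others tend to those of the Bakry--\'Emery tensor
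\[
\Ric^\Phi=\Ric-\nabla^2\Phi-\tfrac16\,d\Phi^2
\]
of the base, compare \cite{Lot}. We show that $k$-positivity of $\Ric^\Phi$ is preserved by \emph{all} surgeries of codimension at least three, provided that $2k\ge\dim U+9$. The bordism argument of Gromov and Lawson then produces a suitable weighted metric on $U$.

In general we obtain something weaker than a bundle. Up to the image of $J$, each class contains a manifold $P$ which is glued from bundles with fibres $(S^3)^l$, $l\ge2$, in the pattern of a normal crossing divisor. The reason is that the cokernel of $J$ has Adams--Novikov filtration at least two, apart from the classes detected by $\alpha$, and each filtration step can be made to contribute one $3$-sphere. At the prime $2$ this is where the hypothesis $\alpha=0$ enters, through a theorem of Andrews and Miller \cite{AM}. We construct compatible weighted metrics on the bases of all the bundles and assemble them to a metric on $P$.

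\subsection*{Outline of the paper}
Section \ref{sec:prelim} introduces weighted metrics and normal crossing configurations, states the general version of the main result, and recalls the homotopy theory we need. In Section \ref{sec:main} we prove the weighted surgery theorem (\ref{sec:surgery}), construct the metric on $P$ (\ref{sec:metrics}), and show that the manifolds $P$ represent the required classes (\ref{sec:thom} and \ref{sec:lift}). The parts are put together in \ref{sec:assemble}. Section \ref{sec:epilog} lists what remains open, and Appendix \ref{sec:app} contains the curvature formulas.

\tableofcontents

\section{Preliminaries}\label{sec:prelim}

\subsection{Curvature conditions}
Let $B$ be a symmetric bilinear form on a Euclidean space of dimension $n$. For $1\le k\le n$ let $S_k(B)$ be the sum of its $k$ smallest eigenvalues, and put $S_k(B)=+\infty$ for $k>n$. Since $S_k(B)$ is the minimum of the traces of $B$ over $k$-planes, it is monotone and Lipschitz in $B$. If $S_k(B)>0$, then $S_{k'}(B)\ge S_k(B)$ for $k'\ge k$.

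\begin{lem}\label{lem:linear}
Let $B=B_1\oplus B_2\oplus B_3$ be an orthogonal sum, where $B_1$ and $B_2$ are defined on spaces of dimensions $n$ and $l$. Suppose that $S_k(B_1)\ge\mu>0$, that $B_1\ge-C$ with $C\ge0$, that $B_2\ge0$, and that $B_3\ge\mu+nC$. Then $S_{k+l}(B)\ge\mu$.
\end{lem}

\begin{proof}
Choose $k+l$ eigenvalues of $B$. If one of them belongs to $B_3$, their sum is at least $\mu$. Otherwise at least $k$ of them belong to $B_1$, and the rest are non-negative.
\end{proof}

\begin{defn}
A \emph{weighted metric} on a manifold is a pair $(g,\Phi)$ of a Riemannian metric and a smooth function. It is \emph{$k$-positive} if the tensor
\[
\Ric^\Phi(g)\coloneqq\Ric(g)-\nabla^2\Phi-\tfrac16\,d\Phi\otimes d\Phi
\]
satisfies $S_k(\Ric^\Phi(g))>0$ everywhere.
\end{defn}

\subsection{Surgery stability}
We will use the following result. Like the theorem of Gromov and Lawson, it changes the metric only near the surgery sphere.

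\begin{thm}[{\cite{Wol,Hoe}}]\label{thm:wolfson}
For $2\le k\le d$, the existence of a metric of $k$-positive Ricci curvature on a $d$-manifold is preserved by surgeries of codimension at least $\max\{3,d+2-k\}$.
\end{thm}

For weighted metrics and large $k$, the codimension restriction no longer depends on $k$.

\begin{thm}\label{thm:surgery}
Let $(n+9)/2\le k\le n$ and let $X^n$ carry a $k$-positive weighted metric. Then the result of a surgery of codimension at least three in the interior of $X$ carries a $k$-positive weighted metric which agrees with the given one outside a small neighbourhood of the surgery sphere.
\end{thm}

The proof is given in Section \ref{sec:surgery}. We use the theorem in the following form.

\begin{cor}\label{cor:bordism}
Let $(n+9)/2\le k\le n$. Let $X$ and $X'$ be compact oriented $n$-manifolds with the same, possibly empty, boundary. Suppose that $X$ is simply connected and not spin, and that $X\cup(-X')$ admits a stably complex structure. Then for each $k$-positive weighted metric on $X'$ there is one on $X$ which agrees with it on a collar of the boundary.
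\end{cor}

\begin{proof}
The complex bordism ring is generated by complex projective spaces and Milnor hypersurfaces \cite{Stong}. The latter are projective bundles over projective spaces, so all generators have positive Ricci curvature \cite[Chapter 9]{Bes}. Hence there is a closed manifold $X''$ with $\Ric>0$ and an oriented bordism $Z$, relative to the boundary, from $X'\amalg X''$ to $X$. By adding a sphere we make $X''$ non-empty, and we give it the weight $0$.

We now argue as in \cite{GL}. After surgery in its interior, $Z$ is simply connected and $w_2\colon\pi_2(Z)\to\bbZ/2$ is injective. As $X$ is simply connected and not spin, $(Z,X)$ is $2$-connected. So $Z$ is built from $X$ with handles of indices between $3$ and $n$ \cite{Wall}. Thus $X$ arises from $X'\amalg X''$ by interior surgeries of codimension at least three.
\end{proof}

\subsection{Configurations and their links}\label{sec:config}

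\begin{defn}
A \emph{configuration} in a compact manifold $W$ is a family of neat, mutually transverse submanifolds $U_1,\dots,U_{2r}$ of codimension four, with Hermitian structures on their normal bundles $\gamma_i$, such that $U_i\cap U_j\cap\partial W=\emptyset$ whenever $i\le r<j$. For $I\subset\{1,\dots,2r\}$ we write
\[
U_I=\bigcap_{i\in I}U_i,\qquad U_I^\circ=U_I\setminus\bigcup_{j\notin I}U_j .
\]
We call $I$ \emph{mixed} if it meets both $\{1,\dots,r\}$ and $\{r+1,\dots,2r\}$. In this case $U_I$ is a closed manifold.
\end{defn}

By downward induction on $|I|$ we choose compatible tubular neighbourhoods and unitary connections in the usual way. That is, the tube around $U_i$ is identified with the open unit disc bundle of $\gamma_i$. The intersection of the tubes with $i\in I$ is the fibre product of these disc bundles over $U_I$. On this intersection the bundles $\gamma_i$, $i\in I$, are pulled back from $U_I$ together with their metrics and connections, and so are the other tubes.

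Put $t_i=-\log|v|$ at a point $v\neq0$ of the $i$-th tube, and $t_i=0$ outside it. We write $h_i$ for the round metric on the fibres of the unit sphere bundle $S(\gamma_i)$, extended by zero on the horizontal distribution. If $J$ is disjoint from $I$, then
\begin{equation}\label{eq:ends}
U_I^\circ\cap\{t_j>0\text{ for all }j\in J\}\;=\;(0,\infty)^J\times\prod_{j\in J}S(\gamma_j)\big|_{U^\circ_{I\cup J}},
\end{equation}
where the last product is a fibre product.

Fix a smooth unbounded function $\chi\colon\bbR\to[0,\infty)$ which vanishes on $(-\infty,1]$ and has positive derivative on $(1,\infty)$.

\begin{defn}
For $T>0$ consider the functions $N_-=\sum_{i\le r}\chi(t_i/T)$ and $N_+=\sum_{i>r}\chi(t_i/T)$ on $W\setminus\bigcup_iU_i$. The \emph{link} of the configuration is
\[
P=\{N_-=N_+=1\}.
\]
\end{defn}

The link is a closed submanifold of codimension two, and its isotopy class does not depend on $T$. For $r=1$ it is the bundle $S(\gamma_1)\times S(\gamma_2)$ over $U_1\cap U_2$.

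\subsection{Statement of main result, general version}
We identify the framed bordism groups with the homotopy groups of the sphere spectrum $\bbS$. Then $\alpha\colon\pi_d(\bbS)\to\KO_d$ is induced by the unit map.

\begin{thm}\label{thm:general}
Let $d\ge5$. Every $x\in\pi_d(\bbS)$ with $\alpha(x)=0$ is represented by a non-empty closed framed manifold of $(\lfloor d/2\rfloor+2)$-positive Ricci curvature.
\end{thm}

Call a configuration \emph{admissible} if $W$ is stably complex and if, for mixed $I$, each non-empty $U_I^\circ$ of dimension at least five is simply connected and not spin. Theorem \ref{thm:general} is the combination of a geometric and a topological statement.

\begin{thm}\label{thm:link}
Let $d\ge5$. The link of an admissible configuration in a $(d+2)$-manifold admits a metric of $(\lfloor d/2\rfloor+2)$-positive Ricci curvature.
\end{thm}

\begin{thm}\label{thm:represent}
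Let $d\ge5$. Every $x\in\pi_d(\bbS)$ with $\alpha(x)=0$ is represented, modulo $\im J$, by a framing of the link of an admissible configuration.
\end{thm}

\subsection{Homotopy theoretic ingredients}\label{sec:facts}
This subsection only recalls known results. Let $E$ be a spectrum with a map $\bbS\to E$, which we call its unit. Write $\bar E$ for the cofibre and $\partial\colon\bar E\to\Sigma\bbS$ for the connecting map. For $d>0$ put
\begin{align*}
F^2_E&\coloneqq\im\bigl(\partial\wedge\partial\colon\pi_{d+2}(\bar E\wedge\bar E)\to\pi_d(\bbS)\bigr),\\
e_E&\colon\pi_d(\bbS)\cong\pi_{d+1}(\bbS;\bbQ/\bbZ)\longrightarrow\pi_{d+1}(E;\bbQ/\bbZ).
\end{align*}
A unital map $E\to E'$ gives $F^2_E\subset F^2_{E'}$. The group $F^2\coloneqq F^2_{\MU}$ consists of the elements of Adams--Novikov filtration at least two. It is the kernel of the complex $e$-invariant $e_{\MU}$, or $p$-locally of $e_{\BP}$.

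Let $d\ge3$. Then $\alpha$ vanishes on $\im J$, and the following hold by \cite{Ada} and \cite[Theorems 5.2.6 and 5.3.7]{Rav}.
\begin{enumerate}
\item[(H1)] We have $\pi_d(\bbS)=\im J+F^2$, except at the prime $2$ for $d\equiv1\pmod8$. In that case $F^2$ has index two, and there is an element $\mu_d\notin F^2$ with $\alpha(\mu_d)\ne0$ and $\alpha(\eta\mu_d)\ne0$.
\item[(H2)] For $d\equiv3\pmod 8$, the element of order two in $\im J$ lies in $F^2$ and has non-zero real $e$-invariant $e_{\KO}$.
\item[(H3)] For $d\equiv7\pmod8$, a generator $\rho_d$ of the $2$-primary image of $J$ is detected on the $1$-line of the Adams--Novikov spectral sequence by a class which is not annihilated by any power of $\alpha_1$. Here $\alpha_1$ is the class detecting $\eta$.
\end{enumerate}
Finally, let $E_2(\bbS)$ be the $E_2$-term of the $2$-primary Adams--Novikov spectral sequence. Let $\alpha_3$ and $\alpha_4$ be generators of its $1$-line in the stems $5$ and $7$. They satisfy $d_3\alpha_3=\alpha_1^4$ and $d_3\alpha_4=0$ \cite{Rav}.

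\begin{thm}[Andrews--Miller \cite{AM}]\label{thm:AM}
$\alpha_1^{-1}E_2(\bbS)=\bbF_2[\alpha_1^{\pm1},\alpha_3,\alpha_4]/(\alpha_4^2)$.
\end{thm}

\section{Proof of main results}\label{sec:main}

\subsection{Weighted surgery}\label{sec:surgery}
The proof has two parts. We first use the weight to turn a neighbourhood of the surgery sphere into a thin cone. Cones of this kind appear in \cite{PW,HNW}, and thin normal spheres are the basis of the Ricci positive surgery of \cite{SY}. We then convert the cone into a cylinder. This forces the radial Ricci curvature to be negative, and we compensate for it by letting the surgery sphere expand.

\begin{proof}[Proof of Theorem \ref{thm:surgery}]
Let $(g,\Phi)$ be the given weighted metric. Let the surgery sphere be $S^j$, with $n=j+m+1$ and $m\ge2$. The hypothesis gives
\begin{equation}\label{eq:kj}
k\ge j/2+6 .
\end{equation}
Using the framing and the normal exponential map, we identify a tube around the sphere with $S^j\times D^{m+1}$. Let $r$ be the distance to $S^j$.

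\smallskip\noindent\emph{Step 1: creating a cone.}
We have $\Delta\log r=(m-1)r^{-2}+O(r^{-1})$. For $\theta>0$ put $\omega=-\theta\log r$. By \eqref{eq:conformal}, replacing $(g,\Phi)$ by $(e^{2\omega}g,\Phi-(n-2)\omega)$ changes $\Ric^\Phi$ by
\begin{equation}\label{eq:gain}
\theta r^{-2}\bigl((m-1)g+O(r)+O(\theta)\bigr).
\end{equation}
Choose $r_1$ so small that this is at least $\frac12\theta r^{-2}g$ for $r\le r_1$ and all small $\theta$. Cut $\omega$ off on $r_1\le r\le2r_1$ with a fixed cutoff function. For small $\theta$ the result is $k$-positive on $X\setminus S^j$.

Let $g_0$ be the product of $g|_{S^j}$ and the Euclidean metric, and let $\Phi_0$ be the pullback of $\Phi|_{S^j}$. Interpolate between $(g_0,\Phi_0)$ on $r\le r_2$ and $(g,\Phi)$ on $r\ge2r_2$ by a fixed cutoff function of $r/r_2$. In Fermi coordinates the interpolation differs from $(g_0,\Phi_0)$ by terms of size $O(r)$, with first derivatives $O(1)$ and second derivatives $O(r^{-1})$, uniformly in $r_2$. Its weighted Ricci tensor is therefore $O(r^{-1})$, and \eqref{eq:gain} remains valid for it. For small $r_2$ we may thus use the interpolation in place of $(g,\Phi)$.

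Put $\rho=r^{1-\theta}/(1-\theta)$ and $\beta=\theta/(1-\theta)$. For small $\rho$ the new weighted metric has the form
\begin{equation}\label{eq:cone}
d\rho^2+\rho^{-2\beta}\bar g+\delta^2\rho^2g_{S^m},\qquad\bar\Phi+(n-2)\beta\log\rho,
\end{equation}
where $(\bar g,\bar\Phi)$ is a weighted metric on $S^j$ and $\delta=1-\theta=(1+\beta)^{-1}$.

\smallskip\noindent\emph{Step 2: making the cone round and thin.}
Let $H_0=m+(m-1)\beta$. If $\bar g$ were flat and $\bar\Phi$ constant, then by \eqref{eq:warped} the eigenvalues of $\rho^2\Ric^\Phi$ for \eqref{eq:cone} would be
\[
(m-1)\beta-j\beta^2-\tfrac16(n-2)^2\beta^2,\qquad\beta(H_0-1),\qquad(m-1)(\delta^{-2}-1-\beta).
\]
We take $\theta$ so small that the first of these is positive and that $n\beta\le1/10$. Then all three are positive for every $\delta\in(0,1-\theta]$.

Now let $(\bar g,\bar\Phi,\delta)$ run through a smooth path with $0<\delta\le1-\theta$, whose parameter $\tau\in[0,1]$ is a function of $\log\rho$. Rescale the metric by $\rho_*^{-2}$ near a point with $\rho=\rho_*$. If $\rho_*$ and the first two derivatives of $\tau$ are small, the result is $C^2$-close to one of the flat models just considered, up to a constant in the weight. So $\Ric^\Phi$ stays positive definite. For any prescribed $\delta\in(0,1-\theta]$ we can therefore arrange that, on $\rho\le\rho_0$ for some $\rho_0\le1$, the weighted metric is \eqref{eq:cone} with $\bar g=g_{S^j}$ and $\bar\Phi=0$. The number $\rho_0$ depends on $\delta$, but the estimates below are scale invariant and do not involve it.

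From now on we use the inward coordinate $t=-\rho$ and consider weighted metrics
\[
dt^2+h(t)^2g_{S^j}+a(t)^2g_{S^m},\qquad\Phi(t).
\]
Put $w=h'/h$, $u=-a'/a$, $v=-\Phi'/6$ and $H=mu+6v-jw$. By \eqref{eq:warped} the eigenvalues of $\Ric^\Phi$ in the three directions are $\kappa_t$, $(j-1)h^{-2}+\kappa_h$ and $\kappa_a$, where
\[
\kappa_t=H'-jw^2-mu^2-6v^2,\qquad\kappa_h=Hw-w',\qquad\kappa_a=\frac{m-1}{a^2}+u'-Hu .
\]
On the cone we have $w=\beta/\rho$, $u=1/\rho$, $6v=(n-2)\beta/\rho$ and $H=H_0/\rho$.

\smallskip\noindent\emph{Step 3: the case $k\ge j+2$.}
Rescale so that $\rho_0=1$, and multiply $w,u,v$ by a fixed cutoff function which is $1$ near $\rho=1$ and $0$ near $\rho=1/2$. Then $a\le\delta$, while $\kappa_t$, $\kappa_h$ and $u'-Hu$ are bounded independently of $\delta$. Any $k$ eigenvalues include $\kappa_a$, so the weighted metric is $k$-positive for small $\delta$. It ends in a product cylinder with constant weight. We close it with the product of $(S^m,a^2g_{S^m})$ and a non-negatively curved metric on $D^{j+1}$. For $j=0$ this disc is an interval, and the two ends fit because they have the same $a$ and $\Phi$.

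\smallskip\noindent\emph{Step 4: the case $k\le j+1$.}
Here $j\ge10$ by \eqref{eq:kj}. Introduce a variable $s$ by $ds=H\,dt$, denote $d/ds$ by a dot, and define $y,z,c$ by
\[
jw=yH,\qquad6v=z(1+y)H,\qquad mu=(1-z)(1+y)H,\qquad\dot H=-cH .
\]
Conversely, any smooth functions $y,z,c$ of $s$ determine the weighted metric by integration. In these variables
\begin{gather*}
\kappa_h=\frac{yH^2}{j}\Bigl(1+c-\frac{\dot y}y\Bigr),\qquad\kappa_t=-H^2(c+Q),\\
Q=\frac{y^2}j+(1+y)^2\Bigl(\frac{(1-z)^2}m+\frac{z^2}6\Bigr).
\end{gather*}
We will keep
\begin{equation}\label{eq:star}
\kappa_h>0\qquad\text{and}\qquad\kappa_t+(k-1)\kappa_h>0 .
\end{equation}
On the cone $y,z,c$ are constants with $0<y\le1/10$ and $0<z\le1/10$, and $\kappa_t,\kappa_h>0$. Note that $Q<2/3$ if $y\le1/10$ and $0\le z\le3/4$. If $y\le1$ and $z=3/4$, then $Q\le1/j+1/2<2/3$. We change one function at a time, monotonically.
\begin{enumerate}
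\item Move $c$ to $-3/4$. Both $\kappa_t$ and $\kappa_h$ are positive at the two ends of this move. They are positive in between, because $\kappa_t/H^2$ and $\kappa_h/H^2$ are affine in $c$.
\item Move $z$ to $3/4$, and then move $y$ to $1$ with $\dot y/y\le1/8$. Both $\kappa_t$ and $\kappa_h$ stay positive.
\item Move $c$ to $2/j$. At the end of this move, \eqref{eq:kj} gives
\[
\frac{\kappa_t+(k-1)\kappa_h}{H^2}\ge-\frac3j-\frac12+\frac{k-1}j>0 .
\]
As in (1), it follows that \eqref{eq:star} holds during the whole move.
\item Keep $y,z,c$ constant from then on. Now $\dot h/h=1/j$ and $\dot H/H=-2/j$, so $hH\to0$ as $s\to\infty$.
\end{enumerate}
The functions $y,z,c$ do not depend on $\delta$, and they are bounded together with their derivatives. Hence $|u'|+Hu+\kappa_h\le CH^2$. Moreover $a$ decreases, $H$ increases only on a fixed bounded $s$-interval, and initially $aH=\delta H_0$. So $aH\le C\delta$ throughout. For small $\delta$ we get $\kappa_a\ge\kappa_h$. Then all eigenvalues except the simple eigenvalue $\kappa_t$ are at least $\kappa_h$, and \eqref{eq:star} implies $k$-positivity.

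Stop at a large value of $s$ and rescale so that $h=1$ there. Then $a\le\delta$, since $a/h$ has only decreased. On the next $t$-interval of length one, $w,u,v$ and their derivatives are as small as we like. Cut them off to zero on this interval. Then $\kappa_t$ is close to $0$ and the other eigenvalues exceed $1/2$, so the weighted metric is $2$-positive. It ends in a product cylinder with constant weight. We close it by keeping $a$ and $\Phi$ constant and choosing a concave function $h$ which ends like a round sphere. On this cap $\Ric^\Phi$ is non-negative, with at most one zero eigenvalue.
\end{proof}

\subsection{Construction of metrics}\label{sec:metrics}
Fix an admissible configuration in $W^{d+2}$ and put $k=\lfloor d/2\rfloor+2$. We only consider mixed sets $I$ with $U_I\ne\emptyset$. For these, let
\[
n_I=\dim U_I=d+2-4|I|,\qquad k_I=k+2-|I| .
\]
Since $|I|\ge2$, we have
\begin{equation}\label{eq:range}
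2k_I-n_I=(2k-d)+2+2|I|\ge9 .
\end{equation}
Let $F_i$ be the curvature of $\gamma_i$. Call a weighted metric $(g,\Phi)$ on $U_I^\circ$ \emph{tame} if
\begin{itemize}
\item $\inf S_{k_I}(\Ric^\Phi)>0$ and $\Ric^\Phi$ is bounded below;
\item $\Phi$, $d\Phi$ and $\nabla^2\Phi$ are bounded, and so are $F_i$ and $\nabla F_i$ for $i\in I$.
\end{itemize}

\begin{prop}\label{prop:system}
There are tame weighted metrics $(g_I,\Phi_I)$ on the manifolds $U_I^\circ$ and a number $T_0$ with the following property. If $J$ is disjoint from $I$, then on the set where $t_j>T_0$ for all $j\in J$ we have, in terms of \eqref{eq:ends},
\begin{equation}\label{eq:lift}
g_I=\sum_{j\in J}\bigl(dt_j^2+t_j^{-2}h_j\bigr)+g_{I\cup J},\qquad\Phi_I=\Phi_{I\cup J}.
\end{equation}
\end{prop}

\begin{proof}
We use downward induction on $I$, increasing $T_0$ at each step. Suppose that the metrics have been constructed for all proper supersets of $I$. By the induction hypothesis the formulas \eqref{eq:lift} with $J\ne\emptyset$ agree on overlaps. They define a weighted metric $(g,\Phi)$ on the part of $U_I^\circ$ where $t_j>T_0$ for some $j\notin I$. This part may be empty, and its complement is compact. To extend $(g,\Phi)$ we double the region where it is defined, close off one half of the double, and turn that half into the missing piece by surgery.

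\smallskip\noindent\emph{The double.}
For $T>2T_0$ put $N=\sum_{j\notin I}\chi(t_j/T)$ and $X=\{N\le1\}\subset U_I^\circ$. This is a compact manifold whose complement is an open collar, so $X\simeq U_I^\circ$. Fix a function $f\colon[1,\infty)\to[0,1]$ which is smooth and positive on $(1,\infty)$, with $f(x)=\sqrt{x-1}$ near $1$ and $f=1$ on $[2,\infty)$. Consider the hypersurface
\[
D=\{(p,z)\in U_I^\circ\times\bbR:\ N(p)\ge1,\ |z|=Tf(N(p))\}
\]
with the weighted metric induced by $(g+dz^2,\Phi)$. It consists of two halves $D_\pm=D\cap\{\pm z\ge0\}$ with common boundary $\partial X$. On $\{N\ge2\}$ each half is a copy of $(g,\Phi)$.

At a given point of $D$, the set $J=\{j\notin I:t_j>T/2\}$ is non-empty. Near this point, $D$ is the bundle $\prod_{j\in J}S(\gamma_j)$ over $Z\times U^\circ_{I\cup J}$, with fibre radii $t_j^{-1}$. Here $Z\subset(T/2,\infty)^J\times\bbR$ is the hypersurface given by the same equation as $D$. It is the $T$-fold dilation of a fixed hypersurface with bounded second fundamental form. So Lemma \ref{lem:bundle}(1) applies with $\lambda_j=0$ and $\epsilon=O(1/T)$, and gives
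\begin{equation}\label{eq:split}
\Ric^\Phi(D)=\Ric^{\Phi_{I\cup J}}(g_{I\cup J})\oplus0_{TZ}\oplus B+O(1/T),
\end{equation}
where $B\to+\infty$ uniformly as $T\to\infty$. Since $k_{I\cup J}+\dim Z=k_I$, Lemma \ref{lem:linear} shows that $\inf S_{k_I}(\Ric^\Phi(D))>0$ for large $T$. We fix such a $T$.

\smallskip\noindent\emph{Closing one half.}
Choose $T'$ with $\chi(T'/2T)>2$. Let $b(t)$ be a non-increasing function which equals $1/t$ for $t\le T'$, becomes constant on $[T',2T']$, and then ends in a concave cap, so that $dt^2+b(t)^2g_{S^3}$ closes up smoothly to a $4$-disc. We obtain both pieces by rescaling fixed profiles. The Ricci curvature of this disc on $t\ge T'/2$ is then at least $-O(T'^{-2})$ in the radial direction, and at least a positive multiple of $T'^2$ in the other three.

On $D_-$ replace $t_j^{-1}$ by $b(t_j)$ for all $j\notin I$, and fill in the centres of the discs. We obtain a compact manifold $X'$, diffeomorphic to the closure of $U_I\setminus X$. Near a point where $J=\{j\notin I:t_j>T'/2\}$ is non-empty, $X'$ is a bundle over an open subset of $(U^\circ_{I\cup J},g_{I\cup J})$ whose fibre is a product of $|J|$ such discs. By Lemma \ref{lem:bundle}(2) and Lemma \ref{lem:linear}, the weighted metric on $X'$ is $k_I$-positive if $T'$ is large.

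\smallskip\noindent\emph{Surgery.}
Orient $X'$ so that $X\cup(-X')\cong U_I$. This manifold is stably complex, because $W$ is stably complex and the $\gamma_i$ are complex. If $k_I\le n_I$, then $n_I\ge9$ by \eqref{eq:range}, so $X$ is simply connected and not spin. Corollary \ref{cor:bordism} then gives a $k_I$-positive weighted metric on $X$ which agrees with that of $X'$ near the boundary. If $k_I>n_I$, the curvature condition is vacuous and we take any extension.

Glue $X$ to $D_+$, and identify the result with $U_I^\circ$ by a diffeomorphism which is the projection on $\{N\ge2\}$. This defines $(g_I,\Phi_I)$. It satisfies \eqref{eq:lift} once $T_0$ is increased so that $\chi(T_0/T)\ge2$.

The first tameness condition follows from \eqref{eq:split} and the compactness of $X$. For the second, note that outside a compact set \eqref{eq:lift} describes Riemannian submersions with totally geodesic fibres and bounded O'Neill tensor. The function $\Phi_I$ and the forms $F_i$, $i\in I$, are pulled back along these submersions, so their bounds are inherited from the bases.
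\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:link}]
Form the link $P$ with a parameter $T>2T_0$, and put $\lambda_i=\frac12\chi(t_i/T)$. On $P$ we have $\sum_i\lambda_i=1$ and $0\le\lambda_i\le1/2$, hence $\sum_i\lambda_i^2\le1/2$.

At a given point of $P$, the set $I=\{i:t_i>T/2\}$ is mixed. Near this point, $P$ is the bundle $\prod_{i\in I}S(\gamma_i)$ over $Z\times U_I^\circ$, where $Z\subset(T/2,\infty)^I$ is the submanifold of dimension $|I|-2$ defined by $N_-=N_+=1$. We give $P$ the metric induced by
\[
G=\sum_{i\in I}\bigl(dt_i^2+t_i^{-2}e^{2\lambda_i\Phi_I/3}h_i\bigr)+g_I .
\]
By \eqref{eq:lift}, this expression does not change if an index with $T_0<t_i\le T$ is added to $I$ or removed from it. Hence $G$ is globally defined and smooth.

The submanifold $Z$ is the $T$-fold dilation of a fixed one with bounded second fundamental form. So Lemma \ref{lem:bundle}(1) applies with $\epsilon=O(1/T)$. Since $\sum\lambda_i=1$ and $\frac13\sum\lambda_i^2\le\frac16$, it gives
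\[
\Ric(G)\ge\Ric^{\Phi_I}(g_I)\oplus0_{TZ}\oplus B-O(1/T),
\]
where $B\to+\infty$ uniformly as $T\to\infty$. As $k_I+\dim Z=k$, Lemma \ref{lem:linear} shows that $G$ has $k$-positive Ricci curvature for large $T$.
\end{proof}

\subsection{A Thom spectrum}\label{sec:thom}
Let $Y=\CP^\infty\times\CP^\infty$, with its two tautological line bundles $L_1$ and $L_2$. Let $K$ be the Thom space of $\gamma=L_1\oplus L_2$. Its $K$-theory Thom class is a stable complex vector bundle $\zeta$ of rank zero on $K$, which restricts to $(1-L_1)(1-L_2)$ on the zero section. The Thom spectrum $M\zeta$ has cells in the dimensions $0,4,6,8,\dots$, and the base point of $K$ gives a unit $\bbS\to M\zeta$. Using this unit, form
\[
R\coloneqq\operatorname*{hocolim}_{r}\,M\zeta^{\wedge r}.
\]
The next argument is modelled on Milnor's computation of complex bordism \cite{Mil}. We write $C\eta=\bbS\cup_\eta e^2$.

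\begin{prop}\label{prop:even}
Let $p$ be a prime. Put $V=\bbS$ if $p$ is odd, and $V=C\eta$ if $p=2$. Then $\pi_*(R\wedge V)_{(p)}$ vanishes in odd degrees.
\end{prop}

\begin{proof}
All (co)homology is taken with $\bbF_p$-coefficients. Our spectra have even cells, so the Steenrod algebra acts through its quotient $\calP$ by the ideal generated by the Bockstein. The dual is $\calP_*=\bbF_p[\xi_1,\xi_2,\dots]$ with $|\xi_i|=2(p^i-1)$. The coaction multiplies the Thom class of a line bundle with Chern class $x$ by
\[
\psi(x)=1+\sum_{i\ge1}\xi_ix^{p^i-1}.
\]
The ring $H^*(K)$ injects into $H^*(Y)=\bbF_p[x,y]$. So the coaction multiplies the Thom class $u$ of $M\zeta$ by
\[
\Psi(x,y)=\frac{\psi(x+y)}{\psi(x)\psi(y)}.
\]
If $p^i>2$, the coefficient of $xy^{p^i-2}$ in $\Psi$ is $-\xi_i$ modulo decomposables. If $p=2$, the coefficient of $xy$ is $\xi_1^2$. Hence the subalgebra $\Lambda\subset\calP_*$ generated by the coefficients of $\Psi$ satisfies $\Lambda=\calP_*$ for odd $p$, and $\Lambda+\xi_1\Lambda=\calP_*$ for $p=2$.

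Let $v\in H^0(V)$ be the generator. For $p=2$ its coaction has the coefficients $1$ and $\xi_1$. It follows that the coefficients of the coaction on $u^{\otimes r}\otimes v$ span $\calP_*$ in any prescribed finite range of degrees, once $r$ is large. Dually, no non-zero element of $\calP$ in this range annihilates $u^{\otimes r}\otimes v$.

Write $\calP$ as an increasing union of finite sub-Hopf algebras $\calP(n)$, all containing $\mathrm{Sq}^2$ if $p=2$. For given $n$ and large $r$, the class $u^{\otimes r}\otimes v$ generates a free $\calP(n)$-module. Finite Hopf algebras are self-injective, so there is a retraction onto this submodule. Consider the composite
\[
H^*(M\zeta^{\wedge r}\wedge V)\longrightarrow\calP(n)\longrightarrow H^*(V),\qquad u^{\otimes r}\otimes v\longmapsto1\longmapsto v .
\]
It is the map induced by the unit. Indeed, the target vanishes above degree $2$, and up to that degree the source is generated over $\calP(n)$ by $u^{\otimes r}\otimes v$. Therefore, for every $r_0$, the map
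\begin{equation}\label{eq:transition}
H^*(M\zeta^{\wedge(r_0+r)}\wedge V)\longrightarrow H^*(M\zeta^{\wedge r_0}\wedge V)
\end{equation}
factors through the free $\calP(n)$-module $H^*(M\zeta^{\wedge r_0})\otimes\calP(n)$.

The Adams $E_2$-term of $R\wedge V$ is the abutment of the Cartan--Eilenberg spectral sequence \cite[Section 4.4]{Rav}, which starts from
\[
\operatorname{Ext}^a_{\calP_*}\bigl(\bbF_p,\ \bbF_p[q_0,q_1,\dots]\otimes H_*(R\wedge V)\bigr).
\]
Here $q_i$ has Adams filtration one and stem $2(p^i-1)$, so this group contributes only to stems congruent to $a$ modulo $2$. It commutes with the colimit defining $R$, and in any fixed degree it can be computed over $\calP(n)$ for large $n$. By the factorization of \eqref{eq:transition}, it vanishes for $a>0$.

The Adams spectral sequence is thus concentrated in even stems. It collapses and converges to the homotopy of the $p$-completion \cite{Bou}, which is therefore even. Finally, $R\wedge V$ is connective with even cells, so each of its odd homotopy groups has finite exponent. The $p$-primary part of such a group injects into the homotopy of the $p$-completion.
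\end{proof}

\subsection{Lifting framed bordism classes}\label{sec:lift}

\begin{prop}\label{prop:lift}
For $d\ge3$, the kernel of $\alpha\colon\pi_d(\bbS)\to\KO_d$ is contained in $\im J+F^2_R$.
\end{prop}

\begin{proof}
We may localize at a prime $p$. If $p$ is odd, Proposition \ref{prop:even} shows that the unit of $R$ extends over the even cells of $\MU$. Hence $F^2\subset F^2_R$, and (H1) gives the claim. From now on everything is localized at $2$.

\smallskip\noindent\emph{Step 1: a replacement for $\MU$.}
We imitate Priddy's construction of $\BP$ \cite{Pri}, attaching copies of $C\eta$ instead of single cells. Put $A_0=\bbS$. Let $A_{i+1}$ be the cofibre of a map from a finite wedge of copies of $\Sigma^{2i+1}C\eta$ to $A_i$ whose components generate
\[
[\Sigma^{2i+1}C\eta,A_i]\cong\pi_{2i+3}(A_i\wedge C\eta).
\]
Since $\pi_1(C\eta\wedge C\eta)=0$, induction shows that $A_{i+1}\wedge C\eta$ has no odd homotopy up to degree $2i+3$. The colimit $A$ is of finite type, has even cells, and satisfies $\pi_{\mathrm{odd}}(A\wedge C\eta)=0$.

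The obstructions to a unital map $A\to E$ lie in $\pi_{\mathrm{odd}}(E\wedge C\eta)$. By Proposition \ref{prop:even} and Wood's equivalence $\KO\wedge C\eta\simeq\mathrm{KU}$, there are unital maps
\[
A\to R\qquad\text{and}\qquad A\to\KO .
\]
The spectrum $A\wedge C\eta$ is a retract of $\BP\wedge A\wedge C\eta$, because the latter is obtained from it by attaching even cells. So its homotopy is even and torsion-free, and its Adams--Novikov $E_2$-term is concentrated on the $0$-line. This has two consequences.
\begin{enumerate}
\item[(a)] Multiplication by $\eta$ is injective on $\pi_{\mathrm{odd}}(A)$ and on $\pi_{\mathrm{odd}}(A;\bbQ/\bbZ)$.
\item[(b)] The homotopy of $A\wedge\bar A$ is torsion-free, since this spectrum is filtered by even suspensions of $A\wedge C\eta$.
\end{enumerate}

Suppose that $e_A(x)=0$. Then the class in $\pi_{d+1}(\bbS;\bbQ/\bbZ)$ corresponding to $x$ lifts to $\pi_{d+2}(\bar A;\bbQ/\bbZ)$. Its Bockstein is a torsion class $\tilde x\in\pi_{d+1}(\bar A)$ with $\partial\tilde x=\pm x$. By (b), $\tilde x$ vanishes in $\pi_{d+1}(A\wedge\bar A)$, so it lifts to $\pi_{d+2}(\bar A\wedge\bar A)$. Thus $\ker e_A\subset F_A^2\subset F^2_R$, and it remains to prove
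\begin{equation}\label{eq:goal}
\ker\alpha\subset\im J+\ker e_A .
\end{equation}

\smallskip\noindent\emph{Step 2: the Adams--Novikov spectral sequence of $A$.}
Write $E_2^s(A)$ for the $s$-line. It is concentrated in stems congruent to $s$ modulo $2$. The long exact sequence for $A\wedge C\eta$ shows that $\alpha_1\colon E_2^s(A)\to E_2^{s+1}(A)$ is surjective for $s\ge0$ and injective for $s\ge1$. Since $\alpha_1^{-1}E_2(C\eta)=0$, the unit induces an isomorphism $\alpha_1^{-1}E_2(\bbS)\cong\alpha_1^{-1}E_2(A)$. By Theorem \ref{thm:AM}, the localization map
\[
E_2(A)\longrightarrow\bbF_2[\alpha_1^{\pm1},\alpha_3,\alpha_4]/(\alpha_4^2)
\]
is therefore surjective in filtration $0$ and bijective in positive filtration.

A monomial $\alpha_1^i\alpha_3^a\alpha_4^b$ of filtration $s$, with $b\in\{0,1\}$, has stem $s+4a+6b$. So there is at most one monomial in each bidegree. The differential $d_3$ is $\alpha_1$-linear and can be computed after localization, where it sends this monomial to $a\,\alpha_1^{i+4}\alpha_3^{a-1}\alpha_4^b$. Thus the monomials with $a$ odd support a differential, and those with $a$ even and $s\ge3$ are hit. Hence $E_4^s(A)=0$ for $s\ge3$, and $E_4=E_\infty$. We read off the following.
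\begin{enumerate}
\item[(c)] For even $d$, the subgroup of $\pi_d(A)$ of filtration at least two has order at most two. It vanishes unless $d\equiv0,2\pmod8$.
\item[(d)] For odd $d$, the subgroup of $\pi_d(A)$ of filtration at least two vanishes. The cokernel of the map from $\pi_{d+1}(A)$ to the $0$-line is the image of $d_3$ in stem $d$ and filtration three. It has order at most two, and vanishes unless $d\equiv1,3\pmod8$.
\end{enumerate}

We claim that $e_A(F^2)$ has order at most two, and vanishes unless $d\equiv0,1,2,3\pmod8$. For even $d$ the group $\pi_{d+1}(A;\bbQ/\bbZ)$ is the torsion subgroup of $\pi_d(A)$, and the claim is (c). For odd $d$, an element $x\in F^2$ vanishes in $\pi_d(A)$ by (d), so $e_A(x)\in\pi_{d+1}(A)\otimes\bbQ/\bbZ$. As $e_{\BP}(x)=0$, the class $e_A(x)$ lies in the kernel of
\[
\pi_{d+1}(A)\otimes\bbQ/\bbZ\longrightarrow\BP_{d+1}(A)\otimes\bbQ/\bbZ .
\]
The $0$-line is the intersection of $\BP_*(A)$ with $\pi_*(A)\otimes\bbQ$. So this kernel is the cokernel described in (d), which proves the claim.

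\smallskip\noindent\emph{Step 3: proof of \eqref{eq:goal}.}
Let $\alpha(x)=0$. If $d\equiv1\pmod8$, then $x\in F^2$. Otherwise $x-\mu_d$ would lie in $F^2$ by (H1), so it would vanish in $\pi_d(A)$ by (d), and hence in $\KO_d$. In all other degrees (H1) allows us to assume $x\in F^2$, after subtracting an element of $\im J$. By Step 2 there are four cases to consider.

If $d\equiv2\pmod 8$, the non-zero element of $e_A(F^2)$ is $e_A(\eta\mu_{d-1})$, and it is detected in $\KO$. So $e_A(x)=0$.

In the other three cases it suffices to find an element of $\im J\cap F^2$ on which $e_A$ is non-zero. For $d\equiv3\pmod8$, such an element is given by (H2) and the map $A\to\KO$. For $d\equiv0,1\pmod8$, let $\rho$ be the class from (H3) in degree $d-1$ or $d-2$, respectively. Its representative on the $1$-line survives localization, so $\rho$ is non-zero in $\pi_*(A)$. By (a), so is $\eta\rho$. Hence $e_A(\eta\rho)$ is a non-zero class of odd degree, and by (a) again $e_A(\eta^2\rho)=\eta\,e_A(\eta\rho)\ne0$. Both $\eta\rho$ and $\eta^2\rho$ lie in $\im J\cap F^2$.
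\end{proof}

We now translate Proposition \ref{prop:lift} into geometry. The description of Adams--Novikov filtration by manifolds with corners is due to Laures \cite{Lau}.

\begin{proof}[Proof of Theorem \ref{thm:represent}]
By Proposition \ref{prop:lift} we may assume that $x\in F^2_R$. Then $x\in F^2_E$ with $E=M\zeta^{\wedge r}$ for some $r$. The complement $K^\circ=K\setminus Y$ of the zero section is contractible, so $\bar E$ is the Thom spectrum of the pair $(K^r,(K^\circ)^r)$. By the Pontryagin--Thom construction, a lift of $x$ to $\pi_{d+2}(\bar E\wedge\bar E)$ is represented by the following data:
\begin{itemize}
\item a compact manifold $W^{d+2}$ with a decomposition $\partial W=\partial_-W\cup\partial_+W$;
\item maps $\varphi_1,\dots,\varphi_{2r}\colon W\to K$ with $\varphi_i(\partial_-W)\subset K^\circ$ for $i\le r$ and $\varphi_i(\partial_+W)\subset K^\circ$ for $i>r$;
\item an isomorphism of the stable normal bundle of $W$ with $\sum_i\varphi_i^*\zeta$.
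\end{itemize}
With suitable orientation conventions, $x$ is the class of the framed manifold $\partial_-W\cap\partial_+W$.

Make the maps $\varphi_i$ jointly transverse to $Y$. Then the submanifolds $U_i=\varphi_i^{-1}(Y)$ form a configuration in the stably complex manifold $W$, and $W\setminus\bigcup_iU_i$ is framed. Choose the tubes so small that $N_\pm=0$ on $\partial_\pm W$. Then
\[
\{N_-=1,\ N_+\le1\}\ \cup\ \bigl(\partial_+W\cap\{N_-\le1\}\bigr)
\]
is a framed bordism from the link to $\partial_-W\cap\partial_+W$. So the link represents $x$, for every choice of representative $W$.

It remains to choose $W$ so that the configuration is admissible. For mixed $I$, the manifold $U_I^\circ$ maps to $Y^I\times(K^\circ)^{2r-|I|}\simeq Y^I$, and its stable normal bundle is the pullback of the sum of the bundles $\gamma\oplus\zeta$ on the factors of $Y^I$. If $U_I^\circ$ is non-empty of dimension at least five, finitely many normal surgeries make this map $2$-connected. Afterwards $U_I^\circ$ is simply connected. It is not spin, because $w_2(\gamma\oplus\zeta)=w_2(\gamma)$ is non-zero on $\pi_2(Y)$.

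Each of these surgeries extends to $W$. Indeed, we may assume that the maps $\varphi_i$, $i\in I$, are bundle maps near $U_I$. The bundles $\gamma_i$, $i\in I$, extend over the handle of the surgery. Attaching the fibre product of their disc bundles to $W\times[0,1]$ gives a bordism of the above data, relative to $\partial W$. It performs the surgery on $U_I$, and it changes $U_{I'}$ only if $I'\subset I$. We treat the mixed sets in order of decreasing cardinality and obtain an admissible configuration.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general} and its consequences}\label{sec:assemble}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Theorem \ref{thm:represent}, $x$ is represented by the disjoint union of a framed standard sphere and the link of an admissible configuration. Apply Theorem \ref{thm:link} to the link.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
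A metric of $k$-positive Ricci curvature has positive scalar curvature, so the condition $\alpha(\Sigma)=0$ is necessary \cite{Hit}. For the converse we may take $k=\lfloor d/2\rfloor+2$. The manifold $\Sigma$ admits a stable framing \cite{KM}. By Theorem \ref{thm:general} there is a framed bordism $Z$ from a non-empty manifold $P$ of $k$-positive Ricci curvature to $\Sigma$.

Framed surgery below the middle dimension makes $Z$, and hence the pair $(Z,\Sigma)$, $(\lceil d/2\rceil-1)$-connected. By \cite{Wall}, $Z$ is then built from $\Sigma$ with handles of indices between $\lceil d/2\rceil$ and $d$. So $\Sigma$ is obtained from $P$ by surgeries of codimension at least $\lceil d/2\rceil=d+2-k\ge3$. Theorem \ref{thm:wolfson} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Necessity is again \cite{Hit}. If $\alpha(M)=0$, then $\alpha(\Sigma)=\alpha(M\#\Sigma)=0$. So $-\Sigma$ has $k$-positive Ricci curvature by Theorem \ref{thm:A}, and so does $M\cong(M\#\Sigma)\#(-\Sigma)$ by Theorem \ref{thm:wolfson}.
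\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
If $\alpha(\Sigma_f)=0$, then $\Sigma_f$ has $(k+1)$-positive Ricci curvature by Theorem \ref{thm:A}. So does $g+dt^2$. By Theorem \ref{thm:wolfson} we can form $(M\times[0,1])\#\Sigma_f$ without changing the metric near the boundary. For a suitable orientation of $\Sigma_f$, this manifold is diffeomorphic to $M\times[0,1]$ by a map which is the identity at one end and $f$ at the other. This gives the concordance. Conversely, a concordance gives positive scalar curvature on the mapping torus $(M\times S^1)\#\Sigma_f$. Since $\alpha(M\times S^1)=0$, it follows that $\alpha(\Sigma_f)=0$.
\end{proof}

\section{Epilog}\label{sec:epilog}
We close with the questions that our argument leaves open.
\begin{enumerate}
\item We prove nothing for $k<\lfloor d/2\rfloor+2$, and in particular nothing about positive Ricci curvature. The ratio $1/2$ enters twice. One source is Theorem \ref{thm:wolfson}. The other is the term $1/2$ in the estimate $Q\le1/j+1/2$ of Section \ref{sec:surgery}. It equals $4/(6+2)$, where $6$ is the dimension of the fibre $S^3\times S^3$ and $2$ is the dimension of the smallest normal sphere.
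\item For a general simply connected manifold, the relevant bordism class need not have filtration two, so it need not be represented by a link. We do not know whether the conclusion of Theorem \ref{thm:A} holds for all simply connected spin manifolds.
\item The neck of Section \ref{sec:surgery} does not give an analogue for positive $p$-curvature with $p$ proportional to $d$. Planes tangent to $S^j$ have sectional curvature $h^{-2}-w^2$, which is negative on part of the neck.
\item We do not know whether concordance can be replaced by isotopy in Corollary \ref{cor:C}.
\end{enumerate}

\appendix
\section{Curvature computations}\label{sec:app}

Let $\tilde g=e^{2\omega}g$ and $\tilde\Phi=\Phi-(n-2)\omega$ on an $n$-manifold. The formulas for a conformal change \cite[1.159]{Bes} give
\begin{align*}
\Ric(\tilde g)&=\Ric(g)-(n-2)\nabla^2\omega-(\Delta\omega)g+O(|d\omega|^2),\\
\tilde\nabla^2\tilde\Phi&=\nabla^2\Phi-(n-2)\nabla^2\omega+O(|d\omega|\,|d\tilde\Phi|),
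\end{align*}
where $\Delta=\operatorname{tr}\nabla^2$ and all norms refer to $g$. The Hessians of $\omega$ cancel, so
\begin{equation}\label{eq:conformal}
\Ric^{\tilde\Phi}(\tilde g)=\Ric^\Phi(g)-(\Delta\omega)g+O\bigl(|d\omega|^2+|d\omega|\,|d\Phi|\bigr),
\end{equation}
with a constant depending only on $n$.

Next consider $dt^2+h^2g_{S^j}+a^2g_{S^m}$ with a weight $\Phi(t)$. Put $w=h'/h$, $u=-a'/a$, $v=-\Phi'/6$ and $H=mu+6v-jw$. The tensor $\Ric^\Phi$ is diagonal, and its eigenvalues along $\partial_t$, $S^j$ and $S^m$ are
\begin{equation}\label{eq:warped}
\begin{aligned}
-j\frac{h''}h-m\frac{a''}a-\Phi''-\frac{\Phi'^2}6&=H'-jw^2-mu^2-6v^2,\\
(j-1)\frac{1-h'^2}{h^2}-\frac{h''}h-\frac{h'}h\Bigl(m\frac{a'}a+\Phi'\Bigr)&=\frac{j-1}{h^2}-w'+Hw,\\
(m-1)\frac{1-a'^2}{a^2}-\frac{a''}a-\frac{a'}a\Bigl(j\frac{h'}h+\Phi'\Bigr)&=\frac{m-1}{a^2}+u'-Hu .
\end{aligned}
\end{equation}
If $S^j$ is replaced by flat $\bbR^j$, the term $(j-1)h^{-2}$ is omitted.

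\begin{lem}\label{lem:bundle}
Let $(g,\Phi)$ be a weighted metric on $U$, and let $\gamma_i$ be finitely many Hermitian bundles of rank two on $U$ with unitary connections. Suppose that $\Phi$, $d\Phi$, $\nabla^2\Phi$, the curvatures $F_i$ and their derivatives $\nabla F_i$ are bounded. Let $0<\epsilon\le1$. All constants below depend only on these bounds and on the dimensions.
\begin{enumerate}
\item Let $Z$ be a Riemannian manifold with $|\Ric_Z|\le\epsilon$. Let $b_i\colon Z\to(0,\epsilon]$ and $\lambda_i\colon Z\to[0,1]$ be functions such that the gradients and Hessians of $\log b_i$ and $\lambda_i$ have norm at most $\epsilon$. On the bundle $\prod_iS(\gamma_i)$ over $Z\times U$, consider $G=g_Z+g+\sum_ia_i^2h_i$ with $a_i=b_ie^{\lambda_i\Phi/3}$. Then
\[
\Ric(G)=\Bigl(\Ric(g)-\sum_i\lambda_i\nabla^2\Phi-\tfrac13\sum_i\lambda_i^2\,d\Phi^2\Bigr)\oplus0_{TZ}\oplus B+O(\epsilon),
\]
where $B$ is a form on the vertical space with $B\ge C^{-1}\epsilon^{-2}-C$. If all $\lambda_i$ vanish, then $\Ric^\Phi(G)=\Ric^\Phi(g)\oplus0_{TZ}\oplus B+O(\epsilon)$.
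\item Let $\mathcal D$ be a product of rotationally symmetric $4$-discs, one for each $\gamma_i$, whose concentric spheres have radius at most $\epsilon$. The connection metric $G$ on the associated $\mathcal D$-bundle over $U$ satisfies $\Ric^\Phi(G)=\Ric^\Phi(g)\oplus\Ric(\mathcal D)+O(\epsilon)$.
\end{enumerate}
\end{lem}

\begin{proof}
Both metrics are Riemannian submersions, and we use O'Neill's formulas \cite[9.36]{Bes}. On two horizontal vectors, the integrability tensor is $-\frac12$ times the Killing field of the fibre given by the curvatures $F_i$. Since the orbits have radius $O(\epsilon)$, this tensor is $O(\epsilon)$. Its horizontal divergence is also $O(\epsilon)$, by the bounds on $\nabla F_i$ and, in case (1), on $d\log a_i$. The second fundamental form of the fibres is determined by the forms $d\log a_i$ in case (1), so it is bounded, and it vanishes in case (2). Hence all terms which involve the integrability tensor are $O(\epsilon)$. The remaining terms are those of a flat connection.

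In case (2) they give the Ricci tensor of a product. In case (1) they give that of a multiply warped product. Its horizontal part is
\[
\Ric(g_Z+g)-3\sum_i\bigl(\nabla^2\log a_i+(d\log a_i)^2\bigr),
\]
and its eigenvalue on the $i$-th sphere is
\[
2a_i^{-2}-\Delta\log a_i-3\sum_l\langle d\log a_i,d\log a_l\rangle .
\]
Now insert $d\log a_i=\frac13\lambda_i\,d\Phi+O(\epsilon)$ and $\nabla^2\log a_i=\frac13\lambda_i\nabla^2\Phi+O(\epsilon)$.

Finally, suppose that the fibre metric does not depend on the point of $U$. Then the Hessian of $\Phi$ with respect to $G$ has no vertical part, its horizontal part is $\nabla^2\Phi$, and its mixed part is $O(\epsilon)$. This gives the two statements about $\Ric^\Phi(G)$.
\end{proof}

\begin{thebibliography}{CDNZ26}

\bibitem[Ada66]{Ada} J.~F. Adams, \emph{On the groups $J(X)$. IV}, Topology 5 (1966), 21--71.

\bibitem[AM17]{AM} M.~Andrews and H.~Miller, \emph{Inverting the Hopf map}, J. Topol. 10 (2017), 1145--1168.

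\bibitem[BMQ23]{BMQ} M.~Behrens, M.~Mahowald and J.~D. Quigley, \emph{The $2$-primary Hurewicz image of tmf}, Geom. Topol. 27 (2023).

\bibitem[Bes87]{Bes} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[Bou79]{Bou} A.~K. Bousfield, \emph{The localization of spectra with respect to homology}, Topology 18 (1979), 257--281.

\bibitem[CDN26]{CDN} Z.~Chen, S.~Deng and J.~Ni, \emph{Positive sectional curvature on all smooth 13-spheres}, arXiv:2611.10535.

\bibitem[CDNZ26]{CDNZ} Z.~Chen, S.~Deng, J.~Ni and H.~Zhang, \emph{Positive sectional curvature on homotopy nine-spheres}, arXiv:2610.03298.

\bibitem[CZ26]{CZ} H.~Chen and Y.~Zhang, \emph{Metrics with positive Ricci eigenvalue sums on $\mathbb T^k\times\mathbb S^m$}, arXiv:2609.15814.

\bibitem[CW14]{CW1} D.~Crowley and D.~J. Wraith, \emph{Positive Ricci curvature on highly connected manifolds}, arXiv:1404.7446.

\bibitem[CW17]{CW2} D.~Crowley and D.~J. Wraith, \emph{Intermediate curvatures and highly connected manifolds}, arXiv:1704.07057.

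\bibitem[FK20]{FK} G.~Frenck and J.-B. Korda\ss, \emph{Spaces of positive intermediate curvature metrics}, arXiv preprint, 2020.

\bibitem[GG26a]{GG1} F.~Galaz-Garc\'ia, \emph{Positive sectional curvature on the exotic $8$-sphere and order-three homotopy $10$-spheres}, arXiv:2609.38126.

\bibitem[GG26b]{GG2} F.~Galaz-Garc\'ia, \emph{Positive sectional curvature on exotic spheres in infinitely many dimensions}, arXiv:2610.31528.

\bibitem[GL80]{GL} M.~Gromov and H.~B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem[HLY26]{HLY} Y.-H. He, Z.~Liu and S.-T. Yau, \emph{Hitchin's $\alpha$-invariant and positive sectional curvature on homotopy $9$-spheres}, arXiv:2610.33474.

\bibitem[Hit74]{Hit} N.~Hitchin, \emph{Harmonic spinors}, Adv. Math. 14 (1974), 1--55.

\bibitem[Hoe16]{Hoe} S.~Hoelzel, \emph{Surgery stable curvature conditions}, Math. Ann. 365 (2016), 13--47.

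\bibitem[HNW25]{HNW} E.~Hupp, A.~Naber and K.-H. Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure}, Geom. Topol. 29 (2025).

\bibitem[KM63]{KM} M.~Kervaire and J.~Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. 77 (1963), 504--537.

\bibitem[Lau00]{Lau} G.~Laures, \emph{On cobordism of manifolds with corners}, Trans. Amer. Math. Soc. 352 (2000), 5667--5688.

\bibitem[Li26]{Li} W.-Q. Li, \emph{Positive Bakry--\'Emery Ricci curvature on homotopy spheres}, arXiv:2608.24394.

\bibitem[Lot03]{Lot} J.~Lott, \emph{Some geometric properties of the Bakry--\'Emery--Ricci tensor}, Comment. Math. Helv. 78 (2003), 865--883.

\bibitem[Mil60]{Mil} J.~Milnor, \emph{On the cobordism ring $\Omega^*$ and a complex analogue. I}, Amer. J. Math. 82 (1960), 505--521.

\bibitem[PW22]{PW} J.~Pan and G.~Wei, \emph{Examples of Ricci limit spaces with non-integer Hausdorff dimension}, Geom. Funct. Anal. 32 (2022), 676--685.

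\bibitem[Pri80]{Pri} S.~Priddy, \emph{A cellular construction of BP and other irreducible spectra}, Math. Z. 173 (1980), 29--34.

\bibitem[Rav04]{Rav} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, 2nd ed., AMS Chelsea, 2004.

\bibitem[RT24]{RT} P.~Reiser and F.~Tripaldi, \emph{Surgery and positive Bakry--\'Emery Ricci curvature}, arXiv:2410.18859.

\bibitem[SY91]{SY} J.-P. Sha and D.~Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Differential Geom. 33 (1991), 127--137.

\bibitem[Sto92]{Sto} S.~Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann. of Math. 136 (1992), 511--540.

\bibitem[Sto68]{Stong} R.~E. Stong, \emph{Notes on cobordism theory}, Princeton University Press, 1968.

\bibitem[Wal71]{Wall} C.~T.~C. Wall, \emph{Geometrical connectivity. I}, J. London Math. Soc. (2) 3 (1971), 597--604.

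\bibitem[Wol12]{Wol} J.~Wolfson, \emph{Manifolds with $k$-positive Ricci curvature}, in: Variational problems in differential geometry, London Math. Soc. Lecture Note Ser. 394, Cambridge University Press, 2012.

\bibitem[Wra97]{Wra} D.~J. Wraith, \emph{Exotic spheres with positive Ricci curvature}, J. Differential Geom. 45 (1997), 638--649.

\end{thebibliography}

\end{document}
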